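# Spin loops of the planar random field Ising model: the scaling limit and its exact rate of singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Papon and Xia proved that, in a square and for Gaussian disorder, the quenched law of the outermost spin loops of the near-critical random field Ising model is tight, and that its subsequential limits are singular with respect to CLE₃. We prove that the quenched laws of the outermost loops and of the nested loops converge. We identify the limit and show that it is conformally covariant. This holds for boundaries of dimension less than 7/4 and for all disorder with a finite moment of order 15/7; this moment exponent is optimal. We also find the rate of singularity. On outermost loops of diameter greater than $r$, the limit is equivalent to CLE₃, with log-density of order $r^{-19/96}$. Finally, we give a necessary and sufficient condition for an arbitrary exploration of the spins to detect the disorder.

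## 1. Introduction

### Setting

Let $D$ be a bounded Jordan domain. Let $V=V_\delta\subset\delta\mathbb Z^2$ be finite, and let $D_\delta$ be the interior of the union of the closed $\delta$-squares centred at its sites. We assume:

**(D)** Each $D_\delta$ is a Jordan domain, and $\partial D_\delta\to\partial D$ uniformly as curves. For some $\alpha<7/4$, every $\partial D_\delta$ can be covered by $Cs^{-\alpha}$ discs of radius $s$, for all $s\le1$.

Functions on $V$ are identified with step functions vanishing off $D_\delta$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbb C)$.

Let $\lambda\ge0$ be a bounded function on $\mathbb C$, continuous and positive on $D$, and put $\epsilon_x=\delta^{7/8}\lambda(x)$. The disorder, of law $\mathbb P$, satisfies:

**(H)** The $H_x$ are i.i.d. with mean 0 and variance 1, and the limit $b=\lim_{\epsilon\downarrow0}\epsilon^{-15/7}\,\mathbb E\tanh(\epsilon H)$ exists and is finite.

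Clearly $b=0$ if $H$ is symmetric. Also $b=0$ if $\mathbb E|H|^{15/7}<\infty$, by dominated convergence and the bound $|\tanh u-u|\le\min(|u|,|u|^3)$.

Let $\mu_\delta$ be the critical Ising measure on $V$, with plus boundary conditions unless stated otherwise. The random field Ising model (RFIM) is
$$\mu_\delta^H\propto \exp\Big(\sum_x\epsilon_xH_x\sigma_x\Big)\mu_\delta .$$
Put $\Phi_\delta=\delta^{-1/8}\sigma$ and $W_\delta=\delta^{-1}H$. Then $W_\delta$ converges in law, in the Sobolev space of order $-2$ of a large square, to a white noise $W$ on $D$. We also write $\mathbb P$ for the law of $W$.

Interfaces keep plus spins on their left and turn left at ambiguous faces. Let $\Gamma_\delta$ be the resulting collection of loops and $\Gamma_\delta^o$ the outermost ones. Their laws under $\mu_\delta^H$ are $\nu_\delta^H$ and $\nu_\delta^{H,o}$. We use the Polish space of loop collections of [BH], in which large loops are matched in the uniform distance and unmatched loops are charged their diameter. Let $\nu$ be the law of the nested CLE₃ $\Gamma$ in $D$, and $\nu^o$ the law of its outermost loops $\Gamma^o$.

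### Previous results

For disorder with exponential moments, Caravenna, Sun and Zygouras [CSZ] proved convergence of the partition function. Bowditch and Sun [BS] proved convergence of the quenched law of $\Phi_\delta$, and singularity of the limit with respect to the critical magnetization field $\Phi$ of [CGN].

Huang, Papon and Xia [HPX] studied interfaces for Gaussian disorder. In piecewise smooth domains, they showed that the quenched law of the Dobrushin interface converges to a law absolutely continuous with respect to SLE₃. For outermost loops in a square, and for nested loops in smooth domains, they proved tightness and singularity of subsequential limits. They left uniqueness of the limit open. For a coarse-grained statistic at scale $r$, their proof gives a one-sided bound on the log-density with exponent just below $1/36$.

Cahen, Garban and Sepúlveda [CGS] then proved that at criticality $\Phi$ is a measurable function of $\Gamma$. They list the converse as an open problem, so convergence of the RFIM loops does not follow by combining their theorem with [BS].

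### New results

Let $\Gamma\sim\nu$, let $\Phi=\Phi(\Gamma)$, and let $\xi$ be an independent white noise on $D$. Define
$$\mathbb Q=\operatorname{Law}(\xi+\lambda\Phi,\Gamma),\qquad \nu^W=\operatorname{Law}(\Gamma\mid \xi+\lambda\Phi=W).$$
Let $\nu^{W,o}$ be the law of $\Gamma^o$ under $\nu^W$.

**Theorem 1 (scaling limit).** The law of $\xi+\lambda\Phi$ is equivalent to $\mathbb P$, so $\nu^W$ is defined for $\mathbb P$-a.e. $W$.

(a) If $b=0$, then $(W_\delta,\nu_\delta^H,\nu_\delta^{H,o})\to(W,\nu^W,\nu^{W,o})$ in law as $\delta\to0$.

(b) Let $(\tilde D,\tilde\lambda)$ also satisfy our assumptions. Let $\phi:D\to\tilde D$ be conformal, with $\lambda=|\phi'|^{7/8}\,\tilde\lambda\circ\phi$. Then $\phi_*\nu^W=\tilde\nu^{\tilde W}$ a.s., where $\tilde W(f)=W(|\phi'|\,f\circ\phi)$.

(c) There is a centred disorder of variance 1, with all moments of order less than $15/7$, for which the conclusion of (a) fails.

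Let $\mathcal F_r$ be generated by the outermost loops of diameter greater than $r$. We write KL for relative entropy.

**Theorem 2 (rate of singularity).** For a.e. $W$ and every $r>0$, the restrictions of $\nu^W$ and $\nu$ to $\mathcal F_r$ are equivalent. Let $R_r$ be the density of the first with respect to the second.

(a) For small $r$,
$$c\,r^{-19/96}\le\mathbb E\,\mathrm{KL}\big(\nu|_{\mathcal F_r}\,\big\|\,\nu^W|_{\mathcal F_r}\big)\le C\,r^{-19/96}.$$

(b) For a.e. $W$, along $r=2^{-n}$,
$$\log R_r=-r^{-19/96+o(1)}\quad\nu\text{-a.s.},\qquad \log R_r=+r^{-19/96+o(1)}\quad\nu^W\text{-a.s.}$$
In particular $\nu^{W,o}\perp\nu^o$. Under either joint law of $(W,\Gamma)$, the variables $r^{19/96}|\log R_r|$ are tight in $(0,\infty)$ as $r\to0$.

(c) If $W,W'$ are jointly Gaussian white noises with correlation $\tau\in[0,1)$, then $\nu^{W,o}\perp\nu^{W',o}$ a.s.

A *stopping set* is a set of sites $A(\sigma)\supset V^c$ such that $A(\sigma')=A(\sigma)$ whenever $\sigma'=\sigma$ on $A(\sigma)$. Given $(A,\sigma|_A)$, the critical spins follow the Ising measure $\mu_A$ with the spins of $A$ frozen. Put
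$$m_A(x)=\delta^{-1/8}\mu_A(\sigma_x),\qquad S_A=\|\lambda m_A\|^2=\sum_{x\in V}\epsilon_x^2\,\mu_A(\sigma_x)^2 .$$
The next theorem makes precise the heuristic in [HPX] that singularity depends on how much magnetization an exploration sees.

**Theorem 3 (criterion).** Let $b=0$, and take arbitrary $\pm$ boundary conditions and stopping sets $A_\delta$. Consider the two laws of $(H,A_\delta,\sigma|_{A_\delta})$ obtained by sampling $\sigma$ from $\mu_\delta$ or from $\mu^H_\delta$.

- They are mutually contiguous if and only if $S_{A_\delta}$ is tight under $\mu_\delta$.
- Their total variation distance tends to 1 if and only if $S_{A_\delta}\to\infty$ in $\mu_\delta$-probability.

We also extend the interface theorem of [HPX] to rough boundaries and general disorder.

**Theorem 4.** Let $b=0$, and take Dobrushin boundary conditions whose marked points converge to distinct points of $\partial D$. The quenched law of the interface converges jointly with $W_\delta$. The limit is a function of $W$, does not depend on the law of $H$, and is a.s. equivalent to SLE₃.

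### Method and credit

The main new estimate is Proposition 5. It shows that, once the spins on a fine skeleton are known, the remaining partition function is close in $L^1$ to a product involving only one-point functions. Its proof is a discrete form of stochastic localization [E]. It uses the inequality of [DSS] to bound covariances uniformly in the field, as in [BD].

The grid exploration of Section 4 follows [CGS]. Describing a random Gibbs measure by a randomized shift of the noise is Shamov's view of Gaussian multiplicative chaos [Sh], which was applied to polymers in [QRV].

## 2. Known results used

**(F1)** [DHN] With free boundary conditions, the mean of $\sigma_x\sigma_y$ is at most $C(1+|x-y|/\delta)^{-1/4}$. With plus spins outside $B(x,R)$, the mean of $\sigma_x$ is at most $C(1+R/\delta)^{-1/8}$.

**(F2)** (FKG and [DSS, Corollary 1.3].) For any external field and any boundary condition, $\operatorname{Cov}(\sigma_x,\sigma_y)$ lies between 0 and the zero-field, free-boundary mean of $\sigma_x\sigma_y$.

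**(F3)** Let $\delta\le s\le R$, and suppose the sites of $B(x,2R)$ lie in $V$. Given the spins outside $B(x,2R)$, an interface joins $B(x,s)$ to $B(x,R)^c$ with probability at most $C(s/R)^{1/2}$. This follows from the two-arm exponent $5/8$ and mixing [Wu, Theorem 1.2 and Corollary 5.2]; see also [HPX, Appendix B].

**(F4)** [BH] In Jordan domains with uniformly converging boundaries and constant boundary spins, the critical loops converge in law to nested CLE₃. Its loops are simple, disjoint from each other and from the boundary, and have zero area. The Dobrushin interface converges to SLE₃ [CDHKS].

**(F5)** [CHI] If simply connected lattice domains converge to $U\ni z$ in the Carathéodory sense, the plus magnetization at $z$ is $(c_*+o(1))\delta^{1/8}\mathrm{CR}(z,U)^{-1/8}$. Here CR is the conformal radius and $c_*>0$.

**(F6)** Let $K$ be the CLE₃ carpet, that is, the set of points of $\bar D$ surrounded by no loop. Put $\rho(z)=d(z,K)$ and $d(z)=d(z,\partial D)$. By [SSW] and Koebe's theorem,
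$$\nu(\rho(z)\le s)\le C(s/d(z))^{5/96}.$$
By [MY, Theorem 1.2 and Proposition 1.4], a.s. for every dyadic square $B\Subset D$ the quantity
$$2^{5n/96}\operatorname{Area}\{z:d(z,K\cap B)<2^{-n}\}$$
has a finite limit, and this limit is positive for some $B$.

We record three consequences. First, (F1) and monotonicity give
$$|m_A(x)|\le C(\delta+d(x,A))^{-1/8}.\tag{1}$$

Second, let $\Delta\in[\delta,C]$ bound the diameters of the components of $V\setminus A$. Put $k_{xy}=C(1+|x-y|/\delta)^{-1/4}$ if $x$ and $y$ lie in the same component, and $k_{xy}=0$ otherwise. By (F1) and (F2), the covariances of $\mu_A$ tilted by any external field lie in $[0,k_{xy}]$. Since $\sum_yk_{xy}\le C(\Delta/\delta)^{7/4}$, Schur's test and Taylor's formula give
$$\operatorname{Var}_{\mu_A}\langle\Phi_\delta,f\rangle\le C\Delta^{7/4}\|f\|^2,\qquad \log\mu_A\big[e^{\langle\Phi_\delta-m_A,f\rangle}\big]\le C\Delta^{7/4}\|f\|^2.\tag{2}$$

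Third, fix $\theta$ with $1/4<\theta<\min(1/2,2-\alpha)$. By (D),
$$\sup_\delta\int_{D_\delta}d(z,\partial D_\delta)^{-\theta}dz<\infty,\qquad\int_Dd(z)^{-\theta}dz<\infty.\tag{3}$$
In particular $\|m_{V^c}\|\le C$ for all boundary conditions.

## 3. The entropy estimate

We first centre the disorder. The function $a\mapsto\mathbb E\tanh(\epsilon H-a)$ is strictly decreasing, and its derivative tends to $-1$ as $(\epsilon,a)\to0$. By (H), its zero is $a(\epsilon)=(b+o(1))\epsilon^{15/7}$. Put
$$a_x=a(\epsilon_x),\qquad h_x=\epsilon_xH_x-a_x,\qquad t_x=\tanh h_x,\qquad v_x=\mathbb Et_x^2.$$
By dominated convergence, uniformly in $x$,
$$\mathbb Et_x=0,\qquad \mathbb E(t_x-\epsilon_xH_x)^2=o(\epsilon_x^2),\qquad v_x=(1+o(1))\epsilon_x^2.\tag{4}$$
Define
$$Z_\delta[F]=\mu_\delta\Big[F\prod_{x\in V}(1+t_x\sigma_x)\Big],\qquad J_\delta=\exp\sum_xa_x\sigma_x.$$
Then
$$\mu_\delta^H(F)=\frac{Z_\delta[FJ_\delta]}{Z_\delta[J_\delta]},\qquad\mathbb E|Z_\delta[F]|\le\mu_\delta|F|.\tag{5}$$
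Let $\mathbb Q_\delta=\prod_x(1+t_x\sigma_x)\cdot(\mathbb P\otimes\mu_\delta)$. This is a probability measure with spin marginal $\mu_\delta$.

**Proposition 5.** Fix $A\supset V^c$ and any spins on $A$. Put $p_x=\mu_A(\sigma_x)$ and
$$Z_A=\mu_A\Big[\prod_{x\in V}(1+t_x\sigma_x)\Big],\qquad Y_A=\prod_{x\in V}(1+t_xp_x).$$
For small $\delta$, with constants independent of $A$ and its spins:

1. $\mathbb E[Z_A\log(Z_A/Y_A)]\le C\Delta^{3/2}$, and hence $\mathbb E|Z_A-Y_A|\le C\Delta^{3/4}$.
2. Both $\mathbb E[Z_A\log Z_A]$ and $\mathbb E[-\log Z_A]$ are at most $C(1+S_A)$.
3. $\mathbb E\sqrt{Z_A}\le e^{-cS_A}$.

*Proof.* Number the sites of $V$ as $1,\dots,n$. Put $S=\sum_jv_jp_j^2$, which is comparable to $S_A$ by (4), and $\kappa_j=\sum_iv_ik_{ij}^2$. Then
$$\sum_jv_j\kappa_j\le C\delta^4\sum_{|x-y|\le\Delta}(\delta+|x-y|)^{-1/2}\le C\Delta^{3/2}.\tag{6}$$

Let $\mu_j$ be $\mu_A$ with the fields $h_1,\dots,h_j$ switched on, and put $q_j=\mu_{j-1}(\sigma_j)$. Then $Z_A=\prod_j(1+q_jt_j)$, and
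$$\mu_i(\sigma_j)-\mu_{i-1}(\sigma_j)=\operatorname{Cov}_{\mu_{i-1}}(\sigma_i,\sigma_j)\,\frac{t_i}{1+q_it_i}.\tag{7}$$
If $i\in A$, then $q_i=p_i=\pm1$ and (7) vanishes. If $i\notin A$, then $|p_i|,|q_i|\le\tanh(4\beta_c)<1$, because neither $\mu_A$ nor $\mu_{i-1}$ has a field at $i$. So (7) is at most $Ck_{ij}|t_i|$ in absolute value.

*Part 1.* Let $\mathbb E'$ denote expectation under $Z_A\mathbb P$. Under this law, $H_i$ has conditional density $1+q_it_i\le2$ given $H_1,\dots,H_{i-1}$. By (7) and $\mathbb Et_i=0$, the process $i\mapsto\mu_i(\sigma_j)$ is a martingale. Therefore
$$\mathbb E'(q_j-p_j)^2\le C\kappa_j.$$
Apply the chain rule for relative entropy, and bound each term by the corresponding $\chi^2$ divergence. Sites of $A$ contribute nothing, so
$$\mathbb E'\log\frac{Z_A}{Y_A}\le\sum_{j\notin A}\mathbb E'(q_j-p_j)^2\;\mathbb E\frac{t_j^2}{1+p_jt_j}\le C\sum_jv_j\kappa_j.$$
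Now use (6) and Pinsker's inequality.

*Part 2.* The same argument gives
$$\mathbb E'\log Z_A\le\sum_jv_j\,\mathbb E'q_j^2\le2S+C.$$

For the reverse entropy, we first show that
$$\mathbb E[-\log(1+q_jt_j)]\le Cv_j\,\mathbb Eq_j^2.$$
For $j\notin A$, use $-\log(1+u)\le-u+Cu^2$ on $|u|\le\tanh(4\beta_c)$. For $j\in A$, the left side equals $\mathbb E\log\cosh h_j\pm a_j$, which is at most $Cv_j$.

It remains to bound $U_n$, where $U_j=1+\sum_{i\le j}v_i\mathbb Eq_i^2$. Under $\mathbb P$, the conditional mean of (7) is at most $Ck_{ij}v_i|q_i|$ in absolute value, because $t/(1+qt)=t-qt^2/(1+qt)$. Thus $q_j-p_j$ is the sum of a martingale term and a drift. The martingale term has second moment at most $C\kappa_j$. By Cauchy–Schwarz, the square of the drift is at most $C\kappa_j\sum_{i<j}v_iq_i^2$. Hence
$$U_j\le(1+Cv_j\kappa_j)U_{j-1}+3v_jp_j^2.$$
Iterating and using (6) gives $U_n\le C(1+S)$.

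*Part 3.* Let $T=\sum_xp_xt_x$ and $0<s\le1$. The inequality $e^u\le1+u+u^2$ on $[-1,1]$ gives $\mathbb Ee^{sT}\le e^{s^2S}$. It also gives
$$\mathbb E[Z_Ae^{-sT}]\le e^{2s^2S}\mu_A\big[e^{-s\sum_xv_xp_x\sigma_x}\big]\le e^{-sS+Cs^2S},$$
where the last step is (2). By Cauchy–Schwarz, $(\mathbb E\sqrt{Z_A})^2\le e^{-sS+C's^2S}$. Take $s$ small. ∎

## 4. Exploring the loops along a grid

Fix any sequence $\delta\to0$. By (F4) and Skorokhod's theorem, couple the critical models so that $\Gamma_\delta\to\Gamma$ a.s. Write $\mathbf E$ for expectation in this coupling. The limiting loops are disjoint, and winding numbers are stable under uniform convergence. So nesting relations converge, and $\Gamma^o_\delta\to\Gamma^o$ a.s.

A *skeleton* is a closed, connected, unbounded set $G\subset\mathbb C$ with two properties:

- inside $D$, it is locally a finite union of smooth arcs;
- a.s., every loop of $\Gamma$ that meets $G$ surrounds a point of $G$.

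Its *mesh* is the supremum of the diameters of the components of $\mathbb C\setminus G$.

Let $G_r$ be the set of points with a coordinate in $r(\mathbb Z+\frac12)$. Call $r$ *generic* if a.s. no loop has diameter $2r$, and no loop has the maximum or minimum of a coordinate in $r(\mathbb Z+\frac12)$. All but countably many $r$ are generic, and for these $G_r$ is a skeleton.

For a lattice loop $\ell$, let $N(\ell)$ consist of the endpoints of the edges it crosses, together with the fourth corner of each face where it turns right. The turning rule gives three facts:

- the spins on $N(\ell)$ determine that $\ell$ is a loop of $\sigma$;
- $N(\ell)$ and its set of plus sites are both nearest-neighbour connected;
- no other loop separates a site of $N(\ell)$ from $\ell$.

Let $G^\delta$ consist of $V^c$ and the sites whose closed square meets $G$. This set is nearest-neighbour connected and infinite. Call a loop *explored* if it surrounds a site of $G^\delta$, or equivalently if it crosses an edge with both ends in $G^\delta$. Put
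$$A=G^\delta\cup\bigcup_{\ell\text{ explored}}N(\ell),\qquad g(x)=\delta+d(x,G^\delta).$$

In the continuum, let $\hat A$ be the union of $G$, $D^c$ and the loops meeting $G$. For $z\notin\hat A$, let $U(z)$ be its component in $\hat A^c$, and let $n(z)$ be the number of those loops that surround $z$. Define
$$m_G(z)=c_*(-1)^{n(z)}\mathrm{CR}(z,U(z))^{-1/8},$$
with $m_G=0$ on $\hat A$. Write $m_r=m_{G_r}$.

**Lemma 6.** The set $A$ is a stopping set, and $(A,\sigma|_A)$ determines the explored loops. For $0<\eta<1/2$,
$$\mathbf E\big[(\delta+d(x,A))^{-\eta}\,\big|\,\text{spins outside }B(x,g(x)/2)\big]\le C_\eta\, g(x)^{-\eta}.\tag{8}$$
Moreover $\mathbf E\|(m_A-m_G)1_B\|^2\to0$ for every compact $B\subset D$. If $G=G_r$, this also holds with $B=\mathbb C$.

*Proof.* Suppose $\sigma'=\sigma$ on $A$. The explored loops of $\sigma$ are then loops of $\sigma'$, and they account for all disagreeing edges within $G^\delta$. So they are exactly the explored loops of $\sigma'$. This proves the first assertion.

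If $\delta+d(x,A)\le s\le g(x)/10$, an explored loop joins $B(x,s)$ to $B(x,g(x)/4)^c$. By (F3), this has conditional probability at most $C(s/g(x))^{1/2}$. Integrating in $s$ gives (8).

The set $A$ is connected, so the components of $V\setminus A$ are simply connected. No site of $A$ is surrounded by an unexplored loop. Indeed, another loop that surrounds a site of $N(\ell)$ surrounds $\ell$, so it is explored if $\ell$ is. Also, explored loops cross only edges with both ends in $A$. Each component of $V\setminus A$ therefore has constant boundary spin $(-1)^n$, where $n$ counts the explored loops around it.

Let $\ell_\delta\to\ell\in\Gamma$. If $\ell$ meets $G$, it surrounds a point of $G$, so $\ell_\delta$ is eventually explored. Otherwise $\ell$ and its interior are at positive distance from $G\cup D^c$, so $\ell_\delta$ is eventually unexplored. Small explored loops lie close to $G^\delta$. Hence $A\to\hat A$ in the Hausdorff distance.

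For $z\notin\hat A$, the lattice component of $z$ thus converges to $U(z)$ in the Carathéodory sense. The number of explored loops around $z$ converges to $n(z)$. By (F5), a.s. $m_A\to m_G$ almost everywhere.

Finally, (1) and (8) give $\mathbf E|m_A(x)|^{8\theta}\le Cg(x)^{-\theta}$. The integral of the right side is bounded in $\delta$ on compact subsets of $D$. For $G=G_r$, it is bounded on all of $D_\delta$ by (3). Since $8\theta>2$, uniform integrability gives the claimed convergence. ∎

We now recover the field $\Phi$, as in [CGS]. By (2),
$$\mathbf E\langle\Phi_\delta-m_A,f\rangle^2\le C\operatorname{mesh}(G)^{7/4}\|f\|^2.$$
Together with Lemma 6 for $G_r$, this shows that $\langle\Phi_\delta,f\rangle$ is Cauchy in $L^2$ for every $f\in L^2$. Its limit $\Phi(f)$ satisfies $\mathbf E\Phi(f)^2\le C\|f\|^2$ and
$$\mathbf E\big(\Phi(f)-\langle m_G,f\rangle\big)^2\le C\operatorname{mesh}(G)^{7/4}\|f\|^2.\tag{9}$$
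Here $f$ is arbitrary if $G=G_r$, and compactly supported in $D$ for other skeletons. In particular, $\Phi$ is a function of $\Gamma$. Summing (9) over a Fourier basis shows that $\lambda m_r\to\lambda\Phi$ in probability in the Sobolev space of order $-2$.

## 5. Proof of Theorem 1

On a second probability space, couple the disorders so that $W_\delta\to W$ a.s. Since $\mathbb EW_\delta(f)^2\le\|f\|^2$, approximation by smooth functions shows that $W_\delta(f_\delta)\to W(f)$ in probability whenever $f_\delta\to f$ in $L^2$. For $f\in L^2(D)$, write $\mathcal E(f)=\exp(W(f)-\frac12\|f\|^2)$.

**Step 1: products.** Let $f_\delta$ be deterministic functions on $V$ with $|\delta^{1/8}f_\delta|\le1$ and $f_\delta\to f$ in $L^2$. We claim that
$$\prod_x\big(1+\delta^{1/8}f_\delta(x)t_x\big)\to\mathcal E(\lambda f)\quad\text{in }L^1(\mathbb P).\tag{10}$$
Put $w_x=\delta\lambda(x)f_\delta(x)$. The $L^2$ convergence gives $\sum w_x^2\to\|\lambda f\|^2$ and $\max|w_x|\to0$. Consequently, in probability,
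$$\sum w_xH_x\to W(\lambda f),\qquad\sum w_x^2H_x^2\to\|\lambda f\|^2,\qquad\max|w_xH_x|\to0.$$
The last two limits follow by truncating $H^2$. By (4), all three limits persist when $w_xH_x$ is replaced by $\delta^{1/8}f_\delta(x)t_x$. Expanding the logarithm proves (10) in probability. Both sides are positive with mean 1, so the convergence holds in $L^1$.

**Step 2: Lipschitz observables.** Let $F$ be a 1-Lipschitz function of loop collections with $|F|\le1$. Explore along $G_r$, with $r\le1$ generic. Unexplored loops have diameter at most $2r$, so $F(\Gamma_\delta)$ is within $2r$ of a function of $(A,\sigma|_A)$. By (5) and part 1 of Proposition 5,
$$\mathbb E\big|Z_\delta[F(\Gamma_\delta)]-\mathbf E[F(\Gamma_\delta)Y_A]\big|\le Cr^{3/4}.$$
By Lemma 6 and (10), $Y_A\to\mathcal E(\lambda m_r)$ in $L^1$ of the product space. Hence, with $M_r[F]=\nu[F\,\mathcal E(\lambda m_r)]$,
$$\limsup_{\delta\to0}\mathbb E\big|Z_\delta[F(\Gamma_\delta)]-M_r[F]\big|\le Cr^{3/4}.$$
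It follows that $M_r[F]$ is Cauchy in $L^1(\mathbb P)$ as $r\to0$, and that $Z_\delta[F(\Gamma_\delta)]$ converges to the same limit $M[F]$. This limit is a function of $W$.

Put $Z=M[1]$. Part 2 of Proposition 5 with $A=V^c$, together with Fatou's lemma, gives $\mathbb E|\log Z|<\infty$. In particular $Z>0$ a.s.

**Step 3: identification.** For bounded continuous $\psi$, the Cameron–Martin formula gives
$$\mathbb E[\psi(W)M_r[F]]=E[\psi(\xi+\lambda m_r)F(\Gamma)].$$
Letting $r\to0$ yields $M[F]=Z\,\nu^W(F)$ and
$$\mathbb Q(dW,d\Gamma)=Z(W)\,\mathbb P(dW)\,\nu^W(d\Gamma).\tag{11}$$
This proves the first assertion of the theorem.

Bounded Lipschitz functions are dense in $L^1(\nu)$, and $\mathbb E|Z\nu^W(F)|\le\nu|F|$ by (11). Combining this with (5), we obtain
$$F_\delta(\sigma)\to F(\Gamma)\text{ in }L^1(\mathbf E)\quad\Longrightarrow\quad Z_\delta[F_\delta]\to Z\nu^W(F)\text{ in }L^1(\mathbb P).\tag{12}$$

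**Proof of (a).** We have $\delta^{-15/8}a_x\to b\lambda^{15/7}1_D$ in $L^2$. Hence $J_\delta\to J:=e^{b\Phi(\lambda^{15/7})}$ in probability. By (2) and (3), $J_\delta$ is bounded in $L^2$, so the convergence holds in $L^1$. For bounded continuous $F$, (5) and (12) now give
$$\mu_\delta^H\big[F(\Gamma_\delta,\Gamma^o_\delta)\big]\to\frac{\nu^W[F(\Gamma,\Gamma^o)J]}{\nu^W[J]}\quad\text{in probability.}\tag{13}$$
If $b=0$, then $J=1$. Applying (13) to a countable convergence-determining class proves (a).

**Proof of (b).** Let $\tilde\Gamma=\phi(\Gamma)$, and let $r$ be generic for $\tilde D$. Then $G=\phi^{-1}(G_r\cap\tilde D)\cup D^c$ is a skeleton. Its mesh tends to 0 with $r$, since $\phi^{-1}$ is uniformly continuous.

Covariance of the conformal radius gives $\tilde m_r\circ\phi=|\phi'|^{-1/8}m_G$. By (9), $\tilde\Phi(f)=\Phi(|\phi'|^{15/8}f\circ\phi)$ for $f\in C_c^\infty(\tilde D)$. Therefore
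$$(\xi+\lambda\Phi)(|\phi'|f\circ\phi)=\tilde\xi(f)+\tilde\Phi(\tilde\lambda f),$$
where $\tilde\xi(f)=\xi(|\phi'|f\circ\phi)$ is a white noise independent of $\tilde\Gamma$. Taking conditional laws proves (b).

**Proof of (c).** Let $H$ be the standardization of the negative of a Pareto variable of index $15/7$. It is bounded above, and $\mathbb P(H<-u)\sim cu^{-15/7}$. Since $u-\tanh u=\int_0^u\tanh^2s\,ds$,
$$\mathbb E\tanh(\epsilon H)=O(\epsilon^3)+\int_0^\infty\tanh^2(s)\,\mathbb P(\epsilon H<-s)\,ds.$$
So (H) holds with $b=c\int_0^\infty s^{-15/7}\tanh^2s\,ds>0$, and (13) applies.

If the conclusion of (a) held, then $X=\Phi(\lambda^{15/7})$ would be $\nu^W$-a.s. equal to a number $x(W)$. By the definition of $\mathbb Q$ and the Cameron–Martin formula, $\nu^{W+f}\propto e^{\Phi(\lambda f)}\nu^W$ for each $f\in L^2(D)$. Thus $x(W+f)=x(W)$ a.s. for each such $f$, and the zero–one law makes $x$ constant. By (11), $X$ would be constant under $\nu$.

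But $X$ has positive variance, because the truncated two-point function of $\Phi$ is nonnegative and diverges on the diagonal [CHI]. ∎

## 6. Proof of Theorem 2

### Upper bound

Let $r\le1$ be generic, and let $A$ be the exploration along $G_r$. Define $A^o\subset A$ as the union of two sets:

- the sites of $G_r^\delta$ that are surrounded by no loop;
- the sets $N(\ell)$ of the explored *outermost* loops.

We check that $A^o$ is a stopping set. Its plus sites are connected to infinity by plus sites of $A^o$: walk along $G_r^\delta$, and go around each outermost loop $\ell$ met on the way using the plus sites of $N(\ell)$. Now suppose $\sigma'=\sigma$ on $A^o$. The explored outermost loops of $\sigma$ are loops of $\sigma'$. They remain outermost, because no loop of $\sigma'$ can surround a plus site of $A^o$. Every site of $G_r^\delta$ is either such a plus site or lies inside one of these loops. Hence $A^o(\sigma')=A^o(\sigma)$.

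This also shows that the exploration determines all outermost loops of diameter greater than $2r$.

By the same detour argument, the sites surrounded by no loop form the infinite plus cluster. Let $\rho_\delta(x)$ be the distance from $x$ to this cluster. Every site of $A^o$ is within $\delta$ of it, so $\delta+d(x,A^o)\ge\rho_\delta(x)$.

For small $\delta$ we have $g(x)\le r$. The event $\{\rho_\delta(x)\le r\}$ then depends only on the spins outside $B(x,g(x)/2)$, since an infinite plus path can be started after its last visit to that ball. Using (1), (8) and $A^o\subset A$, we get
$$\mathbf E\,m_{A^o}(x)^2\le C\,\mathbf E(\rho_\delta(x)\vee r)^{-1/4}+Cg(x)^{-1/4}\mu_\delta(\rho_\delta(x)\le r).$$
Convergence of the loops gives $\liminf\rho_\delta\ge\rho$ in $D$. By (3), $g^{-1/4}$ is uniformly integrable. So (F6) and the identity $\frac14-\frac5{96}=\frac{19}{96}$ give
$$\begin{aligned}\limsup_{\delta\to0}\mathbf ES_{A^o}&\le C\int_D\Big[r^{-19/96}d(z)^{-5/96}+d(z)^{-1/4}+(r/d(z))^{5/96}d(z,G_r)^{-1/4}\Big]dz\\&\le Cr^{-19/96}.\end{aligned}\tag{14}$$
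For the last term we used Cauchy–Schwarz, (3), and $\int_Dd(z,G_r)^{-1/2}dz\le Cr^{-1/2}$.

Consider the pair formed by $W_\delta$ and the outermost loops of diameter greater than $2r$. By (12), its laws under $\mathbb Q_\delta$ and $\mathbb P\otimes\mu_\delta$ converge to the corresponding laws under $\mathbb Q$ and $\mathbb P\otimes\nu$. By data processing and part 2 of Proposition 5, the two discrete laws have relative entropy at most $C(1+\mathbf ES_{A^o})$ in both directions. Relative entropy is jointly lower semicontinuous, so (14) bounds both limiting entropies.

By monotonicity in $r$, for every $r\le1$ the measures $\mathbb Q$ and $\mathbb P\otimes\nu$ are equivalent on $\sigma(W)\vee\mathcal F_r$. The density $L_r$ of $\mathbb Q$ on this $\sigma$-field satisfies
$$\mathbb Q\,|\log L_r|+(\mathbb P\otimes\nu)\,|\log L_r|\le Cr^{-19/96}.\tag{15}$$
By (11), $R_r=L_r/Z$. This proves the equivalence asserted in the theorem.

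### Lower bound

Let $A^*$ consist of the infinite plus cluster and its neighbours. This stopping set determines $\Gamma_\delta^o$. The components of its complement are simply connected and have minus boundary spins. By (F5) and (1), $m_{A^*}$ converges pointwise and locally boundedly on $D\setminus K$ to
$$m^o(z)=-c_*\mathrm{CR}(z,D\setminus K)^{-1/8},$$
where the conformal radius is that of the component containing $z$.

Fix $f\in C_c^\infty(D)$. For bounded continuous $F\ge0$, (2) gives
$$\mathbf E\big[F(\Gamma^o_\delta)e^{\langle\Phi_\delta-m_{A^*},\lambda f\rangle}\big]\le e^{C\|f\|^2}\,\mathbf EF(\Gamma^o_\delta).$$
Apply Fatou's lemma on the event $\{\operatorname{supp}f\cap K=\emptyset\}$, and use $W=\xi+\lambda\Phi$ under $\mathbb Q$. This gives, a.s. on that event,
$$\mathbb Q[e^{W(f)}\mid\Gamma^o]\le\exp\big(\langle\lambda m^o,f\rangle+C\|f\|^2\big).\tag{16}$$

Fix a countable set $\mathcal D\subset C_c^\infty(D)$, closed under rational multiples, whose members supported in $O$ are dense in $L^2(O)$ for every open $O\subset D$. Put
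$$O_r=\{z\in D:\rho(z)>r/2\},\qquad T_r=\int_{O_r}\lambda^2\rho^{-1/4}.$$
The set $O_r$, and the restrictions of $\rho$ and $m^o$ to it, are $\mathcal F_r$-measurable. For $f\in\mathcal D$ supported in $O_r$, Cauchy–Schwarz and (16) give
$$(\mathbb E\sqrt{L_r})^2\le\mathbb E[L_re^{-W(f)}]\;\mathbb E[e^{W(f)}]\le\exp\big(-\langle\lambda m^o,f\rangle+C\|f\|^2\big).$$
Here $\mathbb E$ integrates over $W$ only. Let $f$ approach a small multiple of $\lambda m^o1_{O_r}$. By Koebe's theorem, we obtain
$$\mathbb E\sqrt{L_r}\le e^{-cT_r}\quad\nu\text{-a.s.}\tag{17}$$

Next take a square $B$ with a positive limit in (F6). The set $\{z\in B:\rho(z)<s\}$ and the $s$-neighbourhood of $K\cap B$ differ only within distance $s$ of $\partial B$, hence by area $O(s)$. For dyadic $r$, the area of $\{z\in B:r\le\rho(z)<2r\}$ is therefore asymptotic to a positive multiple of $r^{5/96}$. Since $\inf_B\lambda>0$ and $T_r$ is monotone in $r$,
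$$\liminf_{r\to0}r^{19/96}T_r>0\quad\nu\text{-a.s.}\tag{18}$$

### Conclusion

**(a)** The mean relative entropy equals $(\mathbb P\otimes\nu)[-\log L_r]+\mathbb E\log Z$, so (15) gives the upper bound. Jensen's inequality and (17) give the lower bound $2c\,\nu(T_r)-C$. Now apply (18) and Fatou's lemma.

**(b)** By (17) and Markov's inequality, for $u>0$,
$$(\mathbb P\otimes\nu)(\log L_r>-2cT_r+2u)\le e^{-u},\qquad\mathbb Q(\log L_r<2cT_r-2u)\le e^{-u}.\tag{19}$$
Take $r=2^{-n}$ and $u=n$, and apply Borel–Cantelli to (15) and (19). Together with (18), this shows that eventually
$$c'r^{-19/96}\le\mp\log L_r\le n^2r^{-19/96}$$
for a random $c'>0$. The sign is minus under $\mathbb P\otimes\nu$ and plus under $\mathbb Q$. The bounds (15), (18) and (19) also give the tightness statement for $L_r$.

Since $R_r=L_r/Z$, and $\mathbb Q$ is equivalent to $\mathbb P(dW)\nu^W(d\Gamma)$, part (b) follows. The event $\{R_{2^{-n}}\to\infty\}$ separates $\nu^{W,o}$ from $\nu^o$.

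**(c)** Consider the two laws
$$Z(W)\,\mathbb P(dW,dW')\,\nu^W(d\Gamma)\qquad\text{and}\qquad Z(W')\,\mathbb P(dW,dW')\,\nu^{W'}(d\Gamma).$$
Under the first, $W=\xi+\lambda\Phi$. Under the second, $W=\xi+\tau\lambda\Phi$. In each case $\Gamma\sim\nu$ and $\xi$ is an independent white noise.

By (18), $\|\lambda m^o\|=\infty$. We can therefore choose $\Gamma^o$-measurable $f_n\in\mathcal D$, supported off $K$, with $\|f_n\|\le1/n$ and $\langle\lambda m^o,f_n\rangle\to1$. Apply (16), and its version with $\tau\lambda$ in place of $\lambda$, to $\pm nf_n$. By Borel–Cantelli, $W(f_n)\to1$ a.s. under the first law, and $W(f_n)\to\tau$ a.s. under the second. Since $Z>0$, part (c) follows. ∎

## 7. Proofs of Theorems 3 and 4

**Proof of Theorem 3.** Since $b=0$, (2) and (3) give $\mu_\delta|J_\delta-1|\to0$. Part 2 of Proposition 5 with $A=V^c$ shows that $1/Z_\delta[1]$ is tight. By (5), the joint RFIM law of $(H,\sigma)$ is then at total variation distance $o(1)$ from $\mathbb Q_\delta/Z_\delta[1]$.

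By the same part of the proposition, this last law and $\mathbb Q_\delta$ have bounded relative entropy in both directions, so they are mutually contiguous. We may therefore replace the RFIM law by $\mathbb Q_\delta$ in both assertions.

Write $A=A_\delta$. The pair $(A,\sigma|_A)$ has the same law under $\mathbb P\otimes\mu_\delta$ and under $\mathbb Q_\delta$. Given this pair, $H$ has law $\mathbb P$ and $Z_A\mathbb P$ respectively. Proposition 5 and Jensen's inequality give
$$e^{-C(1+S_A)}\le\mathbb E\min(1,Z_A)\le e^{-cS_A}.$$
The total variation distance equals $1-\mu_\delta[\mathbb E\min(1,Z_A)]$. This proves the second assertion.

If $S_A$ is tight, part 2 of Proposition 5 makes $\log Z_A$ tight under both laws, which gives mutual contiguity. Otherwise, along a subsequence there are $u_\delta\to\infty$ with $\mu_\delta(S_A>u_\delta)\ge\eta>0$. By the last display, the event $\{S_A>u_\delta,\ Z_A\le1\}$ has probability $o(1)$ under $\mathbb Q_\delta$, and at least $\eta-o(1)$ under $\mathbb P\otimes\mu_\delta$. So contiguity fails. ∎

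**Proof of Theorem 4.** Let $\gamma_\delta$ be the interface, and define $N(\gamma_\delta)$ as for loops. Then $A_0=V^c\cup N(\gamma_\delta)$ is a stopping set, and each component of its complement has constant boundary spins.

By (F4), couple so that $\gamma_\delta\to\gamma$ uniformly. The SLE₃ curve $\gamma$ is simple and meets $\partial D$ only at its endpoints. It splits $D$ into two Jordan domains $U^\pm$, which are Carathéodory limits of two components $U_\delta^\pm$ of $V\setminus A_0$.

The sets $\gamma_\delta\cup\partial D_\delta$ are uniformly locally connected. Every point of $\partial U^\pm_\delta$ is joined to this set, outside $U_\delta^\pm$, by a path of length at most $2\delta$. So the complements of $U_\delta^\pm$ are uniformly locally connected. By [P, Corollary 2.4], the Riemann maps converge uniformly on the closed disc, and hence so do the boundary curves.

Let $\hat\Gamma_\delta$ consist of $\gamma_\delta$ and the loops in $U_\delta^\pm$. By (F4), it converges in law to $\gamma$ together with conditionally independent nested CLE₃ in $U^\pm$.

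Now reveal $A_0$, and then run the exploration along $G_r$ in each remaining component. The proof of (8) is unchanged, because $\gamma_\delta$ is also an interface that reaches $G_r^\delta$. The pointwise convergence in Lemma 6 holds in $U^+\cup U^-$, which has full area in $D$. Hence the $L^2$ convergence in Lemma 6 holds as well.

Proposition 5 allows any boundary condition. So Steps 1–3 of Section 5 apply with $\hat\Gamma_\delta$ in place of $\Gamma_\delta$. Since $J_\delta\to1$ in $L^1$, the quenched law converges to a limit that is a function of $W$ and does not depend on the law of $H$.

Finally, (1), (F3) and (3) give
$$\mathbf ES_{A_0}\le C\int_{D_\delta}d(z,\partial D_\delta)^{-1/4}dz\le C.$$
The argument leading to (15) then shows that the limiting laws of $(W,\gamma)$ under $\mathbb Q_\delta$ and under $\mathbb P\otimes\mu_\delta$ have finite relative entropy in both directions. Thus the quenched limit is a.s. equivalent to SLE₃. ∎

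## References

- [BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for near critical Ising models*, Comm. Pure Appl. Math. 77 (2024).
- [BH] S. Benoist, C. Hongler, *The scaling limit of critical Ising interfaces is CLE(3)*, Ann. Probab. 47 (2019).
- [BS] A. Bowditch, R. Sun, *The two-dimensional continuum random field Ising model*, Ann. Probab. 50 (2022).
- [CDHKS] D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen, S. Smirnov, *Convergence of Ising interfaces to Schramm's SLE curves*, C. R. Math. 352 (2014).
- [CGN] F. Camia, C. Garban, C. M. Newman, *Planar Ising magnetization field I*, Ann. Probab. 43 (2015).
- [CGS] P. Cahen, C. Garban, A. Sepúlveda, *The critical Ising magnetization field can be reconstructed from its +/− interfaces*, arXiv:2610.02064.
- [CHI] D. Chelkak, C. Hongler, K. Izyurov, *Conformal invariance of spin correlations in the planar Ising model*, Ann. of Math. 181 (2015).
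- [CSZ] F. Caravenna, R. Sun, N. Zygouras, *Polynomial chaos and scaling limits of disordered systems*, J. Eur. Math. Soc. 19 (2017).
- [DHN] H. Duminil-Copin, C. Hongler, P. Nolin, *Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model*, Comm. Pure Appl. Math. 64 (2011).
- [DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023).
- [E] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
- [HPX] F. Huang, L. Papon, A. Xia, *Scaling limits of the single-curve interface and outermost loops in the planar random field Ising model*, arXiv:2606.13147.
- [MY] J. Miller, Y. Yuan, *Minkowski content construction of the CLE gasket measure*, arXiv:2604.13845.
- [P] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
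- [QRV] J. Quastel, A. Ramírez, B. Virág, *KPZ fluctuations in the planar stochastic heat equation*, arXiv:2210.13607.
- [Sh] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).
- [SSW] O. Schramm, S. Sheffield, D. B. Wilson, *Conformal radii for conformal loop ensembles*, Comm. Math. Phys. 288 (2009).
- [Wu] H. Wu, *Alternating arm exponents for the critical planar Ising model*, Ann. Probab. 46 (2018).
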